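\documentclass[a4paper,11pt,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\actson}{\curvearrowright}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\begin{center}
{\LARGE\bf Orbit equivalence of Bernoulli actions\\[0.3ex] of surface groups and free groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every Bernoulli action of the fundamental group of a closed surface of Euler characteristic $\chi<0$ is orbit equivalent with a Bernoulli action of the free group of rank $1-\chi$. This answers a question of Lewis Bowen. The same holds for all finitely generated elementarily free groups. Both results follow from a theorem about an arbitrary countable group $H$: up to orbit equivalence of Bernoulli actions, attaching a surface with boundary to $H$ has the same effect as taking a free product with a free group.
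\end{abstract}

How much a free ergodic probability measure preserving (p.m.p.) action can be recovered from its orbits depends strongly on the group. For infinite amenable groups, all such actions are orbit equivalent \cite{Dy58,OW79}. At the other extreme, the orbits of a Bernoulli action of an icc property (T) group determine both the group and the action \cite{Po05}.

Bowen discovered that Bernoulli actions of free groups are flexible. The orbit equivalence class of $\F_n \actson X_0^{\F_n}$ does not depend on the base space \cite{Bo09a}, and its stable orbit equivalence class does not depend on the finite rank $n \geq 2$ \cite{Bo09b}. Meesschaert, Raum and Vaes \cite{MRV11} gave elementary proofs of both theorems. They also showed that the factor actions $\Gamma \actson K^\Gamma/K$ are Bernoulli when $\Gamma$ is a free product of infinite amenable groups. Later, Bowen \cite{Bo17} proved that all properly ergodic countable state Markov chains over $\F_n$ are orbit equivalent with a Bernoulli action. All these results start from a free product decomposition of the group.

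The first groups to consider beyond free products are the surface groups. By work of Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT21}, building on \cite{BLPS01,Ga05}, all their free p.m.p.\ actions are treeable. Hjorth's theorem \cite{Hj06} then provides \emph{some} free action of a free group having the same orbits as a given Bernoulli action, but does not identify it. In \cite[Section 1.1]{Bo17}, Bowen asked whether the Bernoulli actions of surface groups, or of other treeable groups, are stably orbit equivalent with Bernoulli actions of free groups. The weaker question whether all Bernoulli actions of one surface group are mutually orbit equivalent is recorded as open in \cite{BL22}. The analogous problem for group von Neumann algebras was recently solved by Shlyakhtenko \cite{Sh26}. We do not use that result.

In this article we answer both questions affirmatively for surface groups and for elementarily free groups. We start from a treeing that is dual to a one-ended forest, an idea taken from \cite{BLPS01,Ga05,CGMT21}. The two sides of an edge of this treeing share an infinite boundary, and so they are far from independent. We therefore add the edges in countably many stages. At each stage, the two sides of a new edge share only a finite amount of data, and they become independent once we condition on it. We then slide the new edges to standard positions, where they are never moved again. Edge sliding is a classical tool, see \cite{Ga00,Hj06,Bo17}. As in \cite{MRV11}, the outcome is recognized through an abstract independence property rather than through a formula.

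We do not settle Bowen's question for all treeable groups. Our general criterion, Theorem \ref{thm.criterion}, requires a treeing that is locally defined and is exhausted by properly embedded subforests. We do not know whether these hypotheses can be removed. For instance, cocompact triangle groups are not covered.

\subsection*{Terminology and notations}

Groups denoted by $\Gamma$, $\Lambda$ or $H$ are countable, null sets are neglected, and $\N=\{0,1,\ldots\}$. We write Bernoulli actions $\Gamma \actson Y^\Gamma$ as $(g\cdot x)_h = x_{hg}$. The base $Y$ is always a standard probability space that is not a single atom. An \emph{orbit equivalence} is an isomorphism of probability spaces mapping orbits onto orbits. A \emph{stable orbit equivalence} is an isomorphism between the restrictions of the orbit relations to non-negligible sets $U$ and $V$. Its \emph{compression constant} is the measure of $V$ divided by the measure of $U$.

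Let $\Sigma$ be a compact connected surface with nonempty boundary, orientable or not. We say that $\Gamma$ is obtained by \emph{attaching $\Sigma$ to $H$} if $\Gamma=\pi_1(Z\cup\Sigma)$, where $Z$ is a connected CW complex with $\pi_1(Z)=H$ and every boundary circle of $\Sigma$ is glued to $Z$ along a loop that has infinite order in $H$. The basic example is $\Gamma=\langle H,a,b \mid [a,b]=h\rangle$ with $h \in H$ of infinite order. A group is \emph{elementarily free} if it has the same first order theory as $\F_2$.

\subsection*{Statement of the main results}

\begin{thmstar}\label{thm.A}
Let $\Gamma$ be the fundamental group of a closed surface of negative Euler characteristic, or a finitely generated elementarily free group. Put $n=1-\chi(\Gamma)$. Then every Bernoulli action of $\Gamma$ is orbit equivalent with every Bernoulli action of $\F_n$.

Hence, if $\Gamma$ and $\Lambda$ are two such groups, any Bernoulli actions of $\Gamma$ and $\Lambda$ are stably orbit equivalent with compression constant $\chi(\Gamma)/\chi(\Lambda)$.
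\end{thmstar}

The rank and the compression constant are the only ones allowed by the theory of cost \cite{Ga00}. We deduce Theorem \ref{thm.A} from the following result.

\begin{thmstar}\label{thm.B}
Let $H$ be any countable group and let $\Gamma$ be obtained by attaching to $H$ a surface $\Sigma$ with $k:=-\chi(\Sigma)\geq 1$. Then every Bernoulli action of $\Gamma$ is orbit equivalent with every Bernoulli action of $H*\F_k$. The orbit equivalence can be chosen $H$-equivariant.
\end{thmstar}

Along the way, we find that the orbit relation of a Bernoulli action of $\F_\infty$ has fundamental group $\R_{>0}$ (Corollary \ref{cor.fund}). In the last section we identify the factor actions $\Gamma \actson K^\Gamma/K$ for the groups in Theorem \ref{thm.A}.

\section{Preliminaries}\label{sec.prelim}

If $\Gamma$ has an element of infinite order, two Bernoulli actions of $\Gamma$ whose bases have the same entropy, finite or infinite, are isomorphic \cite{Or70,St75}. For such $\Gamma$, we may therefore assume that the base is $\N$ with a measure of full support. We may equally assume that it is $\{1,2\}\times\N$ with a product of two measures of full support. Indeed, both families realize every entropy in $(0,\infty]$.

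Let $H\actson(X,\mu)$ be an ergodic p.m.p.\ action and $\cA$ an $H$-invariant $\sigma$-algebra. An \emph{$\cA$-slide} is a bijection between two sets in $\cA$ of the form $x\mapsto h(x)\cdot x$, where $h$ is $\cA$-measurable with values in $H$. It preserves the measure and its inverse is again an $\cA$-slide. By the usual exhaustion argument, any two sets in $\cA$ of equal measure are related by an $\cA$-slide. The same holds for $\cA$-measurable subsets of $X\times\N$ of equal finite measure, if slides may also change the second coordinate in an $\cA$-measurable way.

Let $(Y,\nu)$ be a countable probability space of full support and $I$ a countable set. An \emph{exploration} of $Y^I$ reads the coordinates of $x \in Y^I$ one by one. The next index, or the decision to stop, is a function of the values read so far. If $N(x)\subset I$ is the set of all indices that get read, we call $x|_{N(x)}$ the \emph{outcome}. Such a restriction is always understood to include the knowledge of its domain.

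\begin{lemma}\label{lem.explore}
\begin{enumerate}
\item Conditionally on the outcome of an exploration, the unread coordinates are independent with law $\nu$.
\item If two explorations satisfy $N_1(x)\cap N_2(x)=\emptyset$ for a.e.\ $x$, their outcomes are independent.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $E\subset I$ be finite. The intersection of $\{x \mid N(x)\cap E=\emptyset\}$ with any event determined by the outcome does not depend on the coordinates in $E$. This gives the statement.

2. The event that a given partial outcome occurs after finitely many steps is a cylinder set, supported on the indices read so far. Take such cylinder sets $C_1,C_2$ for the two explorations, with supports $E_1,E_2$. Suppose that $E_1\cap E_2\neq\emptyset$. Stopping the second exploration just before it first reads an index in $E_1$, we get a cylinder set $C_2'\supset C_2$ with support disjoint from $E_1$. Then $C_1\cap C_2'$ has positive measure and $N_1\cap N_2\neq\emptyset$ on it, which is absurd. So $E_1\cap E_2=\emptyset$ and $C_1$ is independent of $C_2$. For each exploration, these cylinder sets are pairwise nested or disjoint and they generate the outcome.
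\end{proof}

\section{Classification of Bernoulli systems}\label{sec.systems}

In this section, $H\actson(X,\mu)$ is a free ergodic p.m.p.\ action of an infinite group.

An \emph{edge family} is a countable family $\Psi=(\psi_i)_{i\in I}$ of measure preserving bijections $\psi_i:A_i\to B_i$ between non-negligible subsets of $X$. Its \emph{cost} is $c(\Psi)=\sum_i\mu(A_i)$. We turn $X$ into a graph by drawing an edge labeled $h$ from $x$ to $h\cdot x$ for all $h\in H-\{e\}$, and an edge labeled $i$ from $x$ to $\psi_i(x)$ for all $x \in A_i$. Denote by $\cR_\Psi$ the relation of belonging to the same component. We call $\Psi$ \emph{acyclic} if collapsing every $H$-orbit to a point yields a forest. In that case, two equivalent points are joined by a unique \emph{reduced path}, i.e.\ a path without backtracking and without two consecutive $H$-edges.

A \emph{marking} is a Borel map $\pi$ from $X$ to a standard Borel space. Denote by $\cA_\pi$ the $\sigma$-algebra generated by the maps $x\mapsto\pi(h\cdot x)$, $h\in H$. We say that $\pi$ is \emph{adapted} to $\Psi$ if all $A_i$ and $B_i$ belong to $\cA_\pi$. For acyclic $\Psi$, let $G_{\Psi,\pi}(x)$ be the component of $x$, viewed as an abstract graph rooted at $x$, with labeled directed edges and with vertices marked by $\pi$. Its vertices are indexed by reduced words, so that $G_{\Psi,\pi}$ takes values in a standard Borel space.

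Removing the edge from $x\in A_i$ to $\psi_i(x)$ cuts $G_{\Psi,\pi}(x)$ into two \emph{halves}, rooted at $x$ and at $\psi_i(x)$. We call $\psi_i$ \emph{independent} for $(\Psi,\pi)$ if these two halves are independent random variables on $A_i$ with its normalized measure.

We call $(\Psi,\pi)$ a \emph{Bernoulli system} over $H$ if the following hold.
\begin{itemize}
\item $\Psi$ is acyclic, $\pi$ is adapted and every $\psi_i$ is independent.
\item The maps $x\mapsto\pi(h\cdot x)$, $h\in H$, are independent and have a nonatomic law.
\item $G_{\Psi,\pi}$ generates the $\sigma$-algebra of $X$.
\end{itemize}

\begin{proposition}\label{prop.classif}
Let $(\Psi,\pi)$ and $(\Phi,\rho)$ be Bernoulli systems over $H$, possibly on different spaces, with $c(\Psi)=c(\Phi)\in(0,\infty]$. Then there is an $H$-equivariant isomorphism of probability spaces carrying $\cR_\Psi$ onto $\cR_\Phi$.
\end{proposition}

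The proof relies on two lemmas, which are also used in the next section.

\begin{lemma}\label{lem.branch}
Let $\Psi=\Psi'\sqcup\Psi''$ be acyclic with an adapted marking $\pi$. Assume that all members of $\Psi''$ are independent for $(\Psi,\pi)$.
\begin{enumerate}
\item Conditionally on $G_{\Psi',\pi}(x)$, the halves attached to it by $\Psi''$-edges are independent. The law of each only depends on the label and direction of the attaching edge.
\item If a member of $\Psi'$ is independent for $(\Psi',\pi)$, it is independent for $(\Psi,\pi)$.
\item If $\Psi'=\emptyset$, the law of $G_{\Psi,\pi}$ is determined by the law of the process $(\pi(h\cdot x))_{h\in H}$ and by the sets $A_i,B_i$, viewed as events for this process.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Fix a reduced word $w$ in $H$ and $\Psi'$, and let $\psi$ be a member of $\Psi''$ or the inverse of one. Let $E$ be the set of $x$ such that $w(x)$ is defined and lies in the domain of $\psi$. For the $\psi$-edge starting at a point $y$, call the half containing $y$ the near half. The map $w$ is measure preserving, and the condition $y\in w(E)$ only depends on the near half. So on $E$, the far half at $w(x)$ is independent of the near half and its law only depends on $\psi$. The near half determines $G_{\Psi',\pi}(x)$ and all the other attached halves. This proves 1.

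2. By 1, the two halves for $(\Psi,\pi)$ arise from the two halves for $(\Psi',\pi)$ by attaching independent random graphs. Since $\pi$ is adapted, the places and the laws of these attachments are determined within each half.

3. By 1, $G_{\Psi,\pi}(x)$ arises from the marked $H$-orbit of $x$ by attaching independent halves. Conditioning on $A_i$ or $B_i$ and omitting one attachment, we get the same description for the halves themselves. By induction on $l$, this determines the law of the part of the graph that is reached through at most $l$ edges of $\Psi$.
\end{proof}

\begin{lemma}\label{lem.slide}
Let $\Psi=\Psi'\sqcup\Psi''$ be acyclic, $\pi$ a marking and $\cA$ the $\sigma$-algebra generated by $G_{\Psi',\pi}$. Assume that every $\psi_i\in\Psi''$ is independent for $(\Psi,\pi)$ and that its domain $A_i$ and range $B_i$ belong to $\cA$. Choose $\cA$-slides $\sigma_i:A_i'\to A_i$ and $\sigma_i':B_i\to B_i'$, and let $\Phi$ be obtained by replacing every $\psi_i\in\Psi''$ with $\sigma_i'\psi_i\sigma_i$.

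Then $\Phi$ is acyclic, $\cR_\Phi=\cR_\Psi$ and $c(\Phi)=c(\Psi)$. The graphs $G_{\Phi,\pi}$ and $G_{\Psi,\pi}$ determine each other, along with the identification of their vertices. The new members are independent for $(\Phi,\pi)$.
\end{lemma}
\begin{proof}
The new edge at $x\in A_i'$ and the old edge at $\sigma_i(x)$ join the same two $H$-orbits. This gives the first three statements. The marked graph of an $\cR_{\Psi'}$-class determines the old endpoints in that class, the new endpoints, and the correspondence between them. So each of the two graphs is computed from the other by moving endpoints class by class. For the same reason, each half of the new edge at $x$ is a function of the corresponding half of the old edge at $\sigma_i(x)$. Since $\sigma_i$ is measure preserving, the new halves are independent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.classif}]
By Lemma \ref{lem.slide} with $\Psi'=\emptyset$, the sets $A_i,B_i$ of a Bernoulli system can be replaced with any sets in $\cA_\pi$ of the same measure, without changing $\cR_\Psi$.

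We next show that edges can be split. Let $\mu(A_i)=\sum_j p_{ij}$ with $p_{ij}>0$. Arrange that $A_i$ and $B_i$ only depend on $\pi(x)$. Partition $A_i$ into sets $A_{ij}$ of measure $p_{ij}$ that only depend on $\pi(x)$, and put $\psi_{ij}=\psi_i|_{A_{ij}}$. Define $\eta_i=j$ on $\psi_i(A_{ij})$, let $\eta_i$ be a dummy symbol outside $B_i$, and put $\pi'=(\pi,(\eta_i)_i)$. We claim that $((\psi_{ij}),\pi')$ is a Bernoulli system.

The marking $\pi'$ is adapted and the graph still generates the $\sigma$-algebra. For $x\in B_i$, the value $\eta_i(x)$ is read from the half attached to $x$ by the incoming edge with label $i$. By Lemma \ref{lem.branch}.1, conditionally on $\cA_\pi$, the variables $\eta_i(h\cdot x)$ with $h\cdot x\in B_i$ are independent with laws $(p_{ij}/\mu(A_i))_j$. Hence the variables $\pi'(h\cdot x)$, $h \in H$, are independent, with a nonatomic law. Finally, on $A_{ij}$, each half of $\psi_{ij}$ is a function of the corresponding half of $\psi_i$. The event $A_{ij}$ only depends on the first half, so conditioning on it preserves independence. The claim follows.

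Two countable lists of positive numbers with the same sum have a common refinement. We may thus assume that $\Psi$ and $\Phi$ have the same index set and that their $i$-th domains have the same measure $p_i$. Identify both spaces of marks with the Lebesgue space $[0,1]$. Slide so that the $i$-th domain and range equal $\{\pi\leq p_i\}$, resp.\ $\{\rho\leq p_i\}$. By Lemma \ref{lem.branch}.3, $G_{\Psi,\pi}$ and $G_{\Phi,\rho}$ now have the same law. Both maps are essentially injective. So $G_{\Phi,\rho}^{-1}\circ G_{\Psi,\pi}$ is an isomorphism of probability spaces, and it intertwines the actions of $H$ and the two edge families.
\end{proof}

\section{From local treeings to Bernoulli systems}

\begin{theorem}\label{thm.criterion}
Let $H<\Gamma$ be an infinite subgroup and let $X=Y^\Gamma$, where the base $(Y,\nu)$ is countable and of full support. Let $\emptyset=T_0\subset T_1\subset\cdots$ be finite edge families for $H \actson X$ whose union $T$ is infinite. Assume the following.
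\begin{enumerate}
\item[(i)] Every member of $T$ is the restriction of an element of $\Gamma$ to a set that depends on finitely many coordinates.
\item[(ii)] $T$ is acyclic and $\cR_T$ is the orbit relation of $\Gamma\actson X$.
\item[(iii)] For all $n \in \N$ and $g\in\Gamma$, there is a finite set $E\subset\Gamma$ such that for a.e.\ $x$ with $(x,g\cdot x)\in\cR_{T_n}$, the reduced path from $x$ to $g\cdot x$ has all its vertices in $E\cdot x$.
\end{enumerate}
Then the orbit relation of $\Gamma\actson X$ equals $\cR_\Psi$ for a Bernoulli system $(\Psi,\pi)$ over $H$ with $c(\Psi)=c(T)$.
\end{theorem}
\begin{proof}
We identify the orbit of $x$ with $\Gamma$ through $g\mapsto g\cdot x$ and put
$$W_n(x)=\{g\in\Gamma\mid (x,g\cdot x)\in\cR_{T_n}\}\;.$$
Give the edges of $T$ length $1$. Give the $H$-edges with label $h$ a length $|h|=|h^{-1}|\in\{1,2,\ldots\}$, chosen such that every value is taken finitely often. The path metric of $T_n$ then has finite balls.

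A finite set $F\subset\Gamma$ containing $e$ is a \emph{window} for $T_n$ if $x|_F$ determines the incoming and outgoing $T_n$-edges at $e$. The edges at $v \in \Gamma$ are then determined by $x|_{Fv}$. By (i), every large enough finite set is a window. For a random subset $N(x)\subset\Gamma$, denote by $\cB(N)$ the $\sigma$-algebra generated by $x\mapsto x|_{N(x)}$.

Put $\cA_0=\cB(H)$. This $\sigma$-algebra is nonatomic. Fix an $\cA_0$-measurable, uniformly distributed $u:X\to[0,1)$ and define
$$S(b)=\{(x,j)\in X\times\N\mid j+u(x)<b\}\;.$$
The set $S(b)$ has measure $b$. We use it to store coordinates of $x$.

We construct by induction windows $F_n$ for $T_n$, increasing acyclic families $\Psi_n$, numbers $b_n\geq n$, and a $Y$-valued function $\beta$ on the increasing sets $S(b_n)$. Let $\pi_n(x)$ consist of $x_e$ and the values $\beta(x,j)$ with $(x,j)\in S(b_n)$. We require the following.
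\begin{enumerate}
\item[(a)] $\cR_{\Psi_n}=\cR_{T_n}$ and $c(\Psi_n)=c(T_n)$. The domains and ranges of $\Psi_n$ belong to $\cA_0$.
\item[(b)] Conditionally on $\cA_0$, the values $\beta(h\cdot x,j)$, where $h\in H$ and $(h\cdot x,j)\in S(b_n)$, are independent with law $\nu$.
\item[(c)] All members of $\Psi_n$ are independent for $(\Psi_n,\pi_n)$.
\item[(d)] The graph $G_{\Psi_n,\pi_n}$ generates $\cB(F_nW_n)$, and it determines the identification of its vertices with the elements of $W_n(x)$.
\end{enumerate}
For $n=0$, take $F_0=\{e\}$, $\Psi_0=\emptyset$ and $b_0=0$. Assume that stage $n$ has been constructed.

\medskip\noindent
{\bf Step 1: choosing a window.} Every $\Gamma$-orbit contains infinitely many $\cR_{T_n}$-classes. Indeed, by ergodicity every $H$-orbit meets infinitely many edges of $T-T_n$, and by acyclicity these lead to distinct classes. So we can take a window $F=F_{n+1}\supset F_n$ for $T_{n+1}$ such that
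\begin{equation}\label{eq.mass}
\int_X \#\{\text{$\cR_{T_n}$-classes meeting $F^{-1}\cdot y$}\}\,d\mu(y)\geq |F_n|+1\;.
\end{equation}
Let $d$ be the path metric of $T_{n+1}$ on $W_{n+1}(x)$. Applying (iii) to the elements of $F^{-1}F$, we find an integer $r\geq1$ such that, for a.e.\ $x$,
\begin{equation}\label{eq.proper}
v,v'\in W_{n+1}(x)\;\;\text{and}\;\; Fv\cap Fv'\neq\emptyset\quad\Longrightarrow\quad d(v,v')\leq r\;.
\end{equation}
Define $N_{-1}(x)=F_nW_n(x)$ and, for $0\leq l\leq r$,
$$N_l(x)=F\,\{v\in W_{n+1}(x)\mid d(v,W_n(x))\leq l\}\;.$$
These sets increase with $l$. They satisfy $N_l(w\cdot x)=N_l(x)w^{-1}$ for $w\in W_n(x)$, and $N_l(x)\subset E_lW_n(x)$ for a finite set $E_l$ not depending on $x$. The set $N_{-1}$ is read by exploring the $T_n$-component of $e$, and $N_l$ is $\cB(N_{l-1})$-measurable. By Lemma \ref{lem.explore}.1 and induction on $l$, the coordinates outside $N_l$ are independent with law $\nu$, conditionally on $\cB(N_l)$.

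\medskip\noindent
{\bf Step 2: storing the new coordinates.} We enlarge the marking once for every $l=0,\ldots,r$. Suppose that $\beta$ is defined on $S(b)$, that (b) and (c) hold, and that (d) holds with $N_{l-1}$ in place of $F_nW_n$. Write $E_l=\{g_1,\ldots,g_J\}$ and
$$U_j=\{x\mid g_j\in N_l(x)-N_{l-1}(x)\;\;\text{and}\;\; g_j\notin g_iW_n(x)\;\text{for all}\; i<j\}\;.$$
Then $U_j\in\cB(N_{l-1})$, and $(w,j)\mapsto g_jw$ is a bijection
$$\{(w,j)\mid w\in W_n(x),\; w\cdot x\in U_j\}\;\longrightarrow\; N_l(x)-N_{l-1}(x)\;.$$
Put $b'=b+\sum_j\mu(U_j)$. Choose a $\cB(N_{l-1})$-slide $\sigma$ from $\bigsqcup_j U_j\times\{j\}$ onto $S(b')-S(b)$ and define $\beta(\sigma(x,j))=x_{g_j}$.

Along the $\cR_{T_n}$-class of $x$, the new values of $\beta$ list every coordinate in $N_l(x)-N_{l-1}(x)$ exactly once, through a $\cB(N_{l-1})$-measurable bijection. So (d) now holds with $N_l$. Moreover, conditionally on the old marked graph, the new values are independent with law $\nu$. Their positions in an $H$-orbit are determined by the old marks on that orbit. Hence (b) and (c) remain true.

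For $l=0$, take $E_0=F$ and list the elements of $F_n$ first. For $j>|F_n|$, substituting $y=g_j\cdot x$ shows that $\mu(U_j)$ is the probability that $g_j^{-1}\cdot y$ is not $\cR_{T_n}$-equivalent to any $g_i^{-1}\cdot y$ with $i<j$. By \eqref{eq.mass}, we get $b'\geq b+1$ in this round.

After the last round, we have defined $b_{n+1}\geq n+1$ and $\pi_{n+1}$. The pair $(\Psi_n,\pi_{n+1})$ satisfies (b) and (c), and it satisfies (d) with $N_r$.

\medskip\noindent
{\bf Step 3: making the new edges independent.} Let $\theta=s|_D$ belong to $T_{n+1}-T_n$, with $s\in\Gamma$, and let $x\in D$. Removing the edge from $e$ to $s$ splits $W_{n+1}(x)$ into $V^-\ni e$ and $V^+\ni s$. Define the finite set
\begin{align*}
C&=\{v \in W_{n+1}(x)\mid d(v,e)\leq r\;\text{and}\; d(v,s)\leq r\}\\
&=\{v\in V^-\mid d(v,e)<r\}\cup\{v\in V^+\mid d(v,s)<r\}\;.
\end{align*}
We call $\tau=(\theta,x|_{FC})$ the \emph{type} of the edge. There are countably many types. By the second formula for $C$, the restriction $x|_{FC}$ is the outcome of a finite exploration. So the set $A_\tau$ of points with type $\tau$ is a cylinder set supported on $FC$. By the first formula, $A_\tau$ and $s\cdot A_\tau$ belong to $\cB(N_r)$. Let $\Theta$ be the family of all $s|_{A_\tau}$. Then $\Psi_n\sqcup\Theta$ is acyclic, generates $\cR_{T_{n+1}}$ and has cost $c(T_{n+1})$.

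We claim that every member of $\Theta$ is independent for $(\Psi_n\sqcup\Theta,\pi_{n+1})$. Condition on $A_\tau$. The coordinates outside $FC$ are still independent with law $\nu$. Exploring $V^-$ reads the indices in $FV^- -FC$, and exploring $V^+$ reads those in $FV^+-FC$. These two sets are a.e.\ disjoint. Indeed, if $v\in V^-$, $v'\in V^+$ and $Fv\cap Fv'\neq\emptyset$, then $d(v,v')\leq r$ by \eqref{eq.proper}. Every path from $v$ to $v'$ crosses the removed edge, so $v,v'\in C$. By Lemma \ref{lem.explore}.2, the restrictions $x|_{FV^-}$ and $x|_{FV^+}$ are independent on $A_\tau$.

The set $V^-$ is a union of $\cR_{T_n}$-classes, and every vertex at distance at most $r$ from $V^-$ lies in $V^-\cup C$. So for every $v\in V^-$, the restriction of $v\cdot x$ to $N_r(v\cdot x)$ is determined by $\tau$ and $x|_{FV^-}$. By Step 2, the same is true for the marks $\pi_{n+1}$ and the $\Psi_n$-edges in $V^-$. It is also true for the $\Theta$-edges in $V^-$, with their types. Thus on $A_\tau$, the first half is a function of $x|_{FV^-}$. Symmetrically, the second half is a function of $x|_{FV^+}$. This proves the claim.

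The graph $G_{\Psi_n\sqcup\Theta,\pi_{n+1}}$ locates its vertices in $\Gamma$: within each $\cR_{T_n}$-class this follows from (d), and the type of a $\Theta$-edge records $s$. It therefore determines $x|_{FW_{n+1}(x)}$. Conversely, this restriction determines the graph.

\medskip\noindent
{\bf Step 4: sliding.} Using Lemma \ref{lem.slide} with $\Psi'=\Psi_n$, slide the domains and ranges of $\Theta$ onto sets in $\cA_0$. Let $\Psi_{n+1}$ be the resulting family, which contains $\Psi_n$. Then (a), (b) and (d) hold at stage $n+1$, and the new members are independent. The marking $\pi_{n+1}$ is adapted to $\Psi_{n+1}$, so Lemma \ref{lem.branch}.2 shows that the members of $\Psi_n$ remain independent. This gives (c) and completes the induction.

\medskip
Put $\Psi=\bigcup_n\Psi_n$ and $\pi(x)=(x_e,(\beta(x,j))_{j\in\N})$, which is defined everywhere because $b_n\to\infty$. By (a), $\Psi$ is acyclic, $\pi$ is adapted, $\cR_\Psi=\cR_T$ and $c(\Psi)=c(T)$. By (b), the variables $\pi(h\cdot x)$, $h \in H$, are independent with the nonatomic law $\nu\times\nu^{\N}$. The $\sigma$-algebra generated by a half for $(\Psi,\pi)$ is the increasing limit of those generated by the corresponding halves for $(\Psi_n,\pi_n)$. So by (c), all members of $\Psi$ are independent. Finally, $\bigcup_nW_n(x)=\Gamma$ by (ii), so that (d) shows that $G_{\Psi,\pi}(x)$ determines $x$.
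\end{proof}

\begin{corollary}\label{cor.free}
Let $H$ be infinite and $1\leq k\leq\infty$. The orbit relation of every Bernoulli action of $H*\F_k$ is given by a Bernoulli system over $H$ of cost $k$.
\end{corollary}
\begin{proof}
We may assume that the base is $\N$. Let $T$ consist of the restrictions of the free generators of $\F_k$ to the sets $\{x\mid x_e=l\}$, $l\in\N$, and exhaust $T$ by finite subfamilies. Reduced paths are given by reduced words, so Theorem \ref{thm.criterion} applies.
\end{proof}

\begin{corollary}\label{cor.fund}
The orbit relation of a Bernoulli action of $\F_\infty$ is isomorphic with its restriction to any non-negligible set. In other words, its fundamental group is $\R_{>0}$.
\end{corollary}
\begin{proof}
By Corollary \ref{cor.free}, the relation is given by a Bernoulli system $(\Psi,\pi)$ over $\Z$ of infinite cost. By ergodicity, it suffices to restrict to a set $U$ that only depends on $\pi(x)$. Splitting and sliding as in the proof of Proposition \ref{prop.classif}, we may assume that all $A_i,B_i$ are contained in $U$. Let $\Z$ act on $U$ by the first return map. Mark $x\in U$ by the sequence of values of $\pi$ from $x$ until just before its first return. These marks are independent along the new action and have a nonatomic law. The halves of each edge carry the same information as before. So we get a Bernoulli system on $U$ of infinite cost, and Proposition \ref{prop.classif} applies.
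\end{proof}

\section{Orbit equivalence of Bernoulli actions of surface groups}\label{sec.surface}

The remaining ingredient is the following lemma.

\begin{lemma}\label{lem.surface}
Let $\Gamma$, $H$ and $k$ be as in Theorem \ref{thm.B}. Equip $Y=\{1,2\}\times\N$ with a product of two probability measures of full support. Then $Y^\Gamma$ carries edge families $T_n$ that satisfy the hypotheses of Theorem \ref{thm.criterion}, with $c(T)=k$.
\end{lemma}

We first derive the main results from it.

\subsection*{Proof of Theorem \ref{thm.B}}

\begin{proof}
The group $H$ has an element of infinite order. By Section \ref{sec.prelim}, every Bernoulli action of $\Gamma$ is isomorphic with one as in Lemma \ref{lem.surface}. By Theorem \ref{thm.criterion}, its orbit relation is given by a Bernoulli system over $H$ of cost $k$. By Corollary \ref{cor.free}, the same is true for every Bernoulli action of $H*\F_k$. Proposition \ref{prop.classif} provides the $H$-equivariant orbit equivalence.
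\end{proof}

\subsection*{Proof of Theorem \ref{thm.A}}

\begin{proof}
A closed surface with Euler characteristic $\chi<0$ is the connected sum of a torus and a closed surface other than the sphere. So its fundamental group is obtained by attaching a one-holed torus to $\F_{-\chi}$. Theorem \ref{thm.B} applies with $k=1$ and $H*\F_1=\F_{1-\chi}$.

Now let $\Gamma$ be finitely generated and elementarily free. We use Sela's classification \cite{Se06}, in the corrected form of \cite{GLS20}: the group $\Gamma$ is an extended tower over the trivial group. This implies that $\Gamma$ is reached from $\{e\}$ through finitely many torsion-free groups, where each step from a group $H$ to the next group $\Lambda$ is of one of the following kinds.
\begin{enumerate}
\item $\Lambda\cong H*\Z$.
\item $H\cong H_1*\cdots*H_q$, and $\Lambda$ is the fundamental group of a connected space built as follows. Take disjoint connected complexes $Z_j$ with $\pi_1(Z_j)=H_j$, and glue to them, along nontrivial loops, the boundary circles of a compact connected surface $\Sigma$ with $\chi(\Sigma)<0$. If $q\geq2$, there is moreover a homomorphism $\rho:\Lambda\to H_1*\cdots*H_q$ that restricts to a conjugation on every $H_j$.
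\end{enumerate}
We check that in the second case, $\Lambda$ is obtained by attaching to $H$ a surface of negative Euler characteristic. This is clear if $q=1$, so let $q\geq2$. Choose $q-1$ disjoint arcs in $\Sigma$ that join one boundary circle glued to $Z_1$ with circles glued to $Z_2,\ldots,Z_q$. The union of the $Z_j$ and these arcs has fundamental group $H$. Cutting $\Sigma$ along the arcs gives a connected surface $\Sigma'$, whose boundary loops have infinite order in $H$. If $\Sigma$ has $b\geq q$ boundary circles and $\chi(\Sigma)=2-\gamma-b$, then $\chi(\Sigma')=q+1-\gamma-b$. We have to exclude two cases.

If $\gamma=0$ and $b\leq q+1$, some $Z_j$ receives exactly one boundary circle. In a planar surface, that circle is a product of conjugates of the others. Composing $\rho$ with the projection onto $H_j$ shows that it is trivial in $H_j$, which is absurd.

If $\gamma=1$ and $b=q$, a product of conjugates of the boundary circles, each taken once, is a square. Apply $\rho$ and project onto $H_1*H_2$. After conjugating, we find a square of the form $h_1wh_2w^{-1}$, with $h_j\in H_j-\{e\}$, where $w$ is empty or is a reduced word that starts in $H_2$ and ends in $H_1$. This word is cyclically reduced and its length is $2$ modulo $4$. But the cyclically reduced length of a square in $H_1*H_2$ is at most $1$ or divisible by $4$. This is again absurd.

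The first group of the tower after $\{e\}$ is $\Z=\F_1$. By Theorem \ref{thm.B} and the above, at every later step the Bernoulli actions of $\Lambda$ are orbit equivalent with Bernoulli actions of $H*\F_k$, where $k=\chi(H)-\chi(\Lambda)\geq1$. Orbit equivalence of free p.m.p.\ actions is preserved under co-induction to a free product with a fixed group, and co-induction preserves Bernoulli actions (see \cite{Bo09a} and \cite[Section 2]{MRV11}). So if a Bernoulli action of $H$ is orbit equivalent with one of $\F_l$, then a Bernoulli action of $H*\F_k$ is orbit equivalent with one of $\F_{l+k}$. By Corollary \ref{cor.free} and Proposition \ref{prop.classif}, the base spaces are irrelevant for these two groups. The first statement of the theorem follows by induction.

The second statement follows from the first and from the theorem of \cite{Bo09b} that Bernoulli actions of $\F_n$ and $\F_m$, $n,m \geq 2$, are stably orbit equivalent with compression constant $(n-1)/(m-1)$.
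\end{proof}

\subsection*{Proof of Lemma \ref{lem.surface}}

\begin{proof}
Put $m=k+1\geq2$. Cut $\Sigma$ into a disc along $m$ disjoint arcs. We may assume that $Z$ has a single vertex and that the endpoints of these arcs are glued to it. Then $Z\cup\Sigma$ consists of $Z$, of $m$ extra edges $a_1,\ldots,a_m$, and of one extra $2$-cell that runs twice over every $a_j$.

Identify the vertices of the universal cover with $\Gamma$, in such a way that $\Gamma$ acts on the right, the lifts of $Z$ have vertex sets $Hg$, and the lifts of $a_j$ join $g$ to $a_jg$. We call the lifts of $a_j$ \emph{arcs of kind $j$}. We call the lifts of the extra $2$-cell \emph{faces}, and index them equivariantly as $f_g$, $g\in\Gamma$. Since the boundary loops have infinite order, $\Gamma$ is the fundamental group of a graph of groups with vertex groups $H$ and $\pi_1(\Sigma)$. In particular, both embed into $\Gamma$. Hence the \emph{dual graph}, in which two faces are joined across each common arc, is a disjoint union of $2m$-regular trees. Choose a transverse direction for every $a_j$. Then each face has one \emph{outgoing} and one \emph{incoming} arc of each kind.

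For a finite set $Q$ of faces, let $\partial Q$ be the set of arcs with exactly one adjacent face in $Q$. The universal cover is simply connected, so every closed edge path bounds a cellular $2$-chain modulo $2$. Therefore:
\begin{equation}\label{eq.mod2}
\parbox{0.8\textwidth}{the arcs that a closed edge path traverses an odd number of times form the set $\partial Q$, for some finite set $Q$ of faces.}
\end{equation}

\medskip\noindent
{\bf The treeing.} Given $x\in Y^\Gamma$, write $x_g=(j(f_g),t(f_g))$. Each face $f$ \emph{drops} its outgoing arc of kind $j(f)$. The face on the other side of this arc is the \emph{parent} $p(f)$. The arcs that are not dropped are \emph{kept}. Since the dual graph is a directed forest, the faces $f,p(f),p^2(f),\ldots$ are distinct.

The kept arcs form a forest on $H\backslash\Gamma$. Otherwise, \eqref{eq.mod2} gives a finite nonempty $Q$ such that $\partial Q$ consists of kept arcs. But some face of $Q$ has its parent outside $Q$, and the arc that it drops lies in $\partial Q$.

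This forest is connected. For $j=1,2$, the face across the incoming arc of kind $j$ of $f$ is a child of $f$ with probability $p_j \in (0,1)$, where $p_1+p_2=1$. As the dual graph is a forest, the descendants of $f$ form a nondegenerate critical Galton--Watson tree, which is a.s.\ finite. The endpoints of the arc dropped by $f$ are joined by the rest of the boundary of $f$. This consists of paths in lifts of $Z$, of kept arcs, and of arcs dropped by children of $f$. By induction on the number of descendants, the endpoints of every dropped arc are joined through kept arcs and lifts of $Z$.

\medskip\noindent
{\bf The exhaustion.} Define
$$L_n=\{f\mid t(f)\geq n,\;\;\text{or}\;\; t(f)\geq t(p^i(f))\;\text{for all}\; 1\leq i\leq n\}\;.$$
The sets $L_n$ decrease, and $L_0$ contains all faces. A given face belongs to $L_n$ with positive probability. We have $\bigcap_nL_n=\emptyset$ a.s., because $t$ is unbounded along every line of ancestors. If $f\notin L_n$, then $t(f)<n$ and one of the first $n$ ancestors of $f$ has a larger value of $t$. This can be repeated at most $n$ times. Hence
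\begin{equation}\label{eq.dense}
\text{for every face $f$, there is an $i\in\{0,\ldots,n^2\}$ with $p^i(f)\in L_n$.}
\end{equation}

For $l \geq 1$, consider the kept outgoing arcs of the faces in $L_{l-1}-L_l$. They are selected by an equivariant rule, so they are given by restrictions of $a_1,\ldots,a_m$ to subsets of $Y^\Gamma$. These subsets depend on finitely many coordinates. Let $T_n$ be the family of the non-negligible restrictions obtained for $l\leq n$. Its edges are the kept outgoing arcs of the faces outside $L_n$. The union $T$ is an infinite family, its edges are all the kept arcs, and $c(T)=m-1=k$. So (i) and (ii) hold.

\medskip\noindent
{\bf An isoperimetric inequality.} Let $Q$ be a finite, nonempty, connected set of faces, and let $\ell$ be the number of arcs in $\partial Q$ that are not edges of $T_n$. We claim that
\begin{equation}\label{eq.isop}
|Q|\leq 2^{n^2+2}\,\ell\;.
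\end{equation}
Every face has an outgoing arc outside $T_n$, and every face in $L_n$ has $m\geq2$ of them. So the faces of $Q$ have at least $|Q|+|Q\cap L_n|$ such arcs. Only $|Q|-1$ arcs have both adjacent faces in $Q$. Therefore $|Q\cap L_n|<\ell$. Also, at most $\ell$ faces of $Q$ have their parent outside $Q$. By \eqref{eq.dense}, every face of $Q$ reaches one of these at most $2\ell$ faces by applying $p$ at most $n^2$ times. Since a face has at most two children, \eqref{eq.isop} follows.

\medskip\noindent
{\bf Proof of (iii).} Fix $n$ and $g$, and fix an edge path $\alpha$ from $e$ to $g$, containing $\ell$ arcs. Assume that $(x,g\cdot x)\in\cR_{T_n}$ and let $\alpha'$ be the reduced path from $e$ to $g$, with its $H$-edges realized in the lifts of $Z$. Apply \eqref{eq.mod2} to the closed path formed by $\alpha$ and $\alpha'$, obtaining a set $Q$. Every arc of $\partial Q$ outside $T_n$ lies on $\alpha$. By \eqref{eq.isop}, every connected component of $Q$ is adjacent to an arc of $\alpha$ and has at most $2^{n^2+2}\ell$ faces. So $Q$ is contained in a finite set that does not depend on $x$. The path $\alpha'$ uses each of its arcs once, so that each of them lies on $\alpha$ or in $\partial Q$. The vertices of the reduced path are $e$, $g$ and the endpoints of these arcs. They thus belong to a finite set that only depends on $n$ and $g$.
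\end{proof}

\section{Factors of Bernoulli actions of surface groups}

Let $K$ be a nontrivial second countable compact group with its Haar measure, acting on $K^\Gamma$ by diagonal left translation. The factor $K^\Gamma/K$ was related to cost by Gaboriau and Seward \cite{GS15}, and its Bernoullicity for treeable groups is mentioned in \cite{Ha19} with a reference to their work. We include a short direct proof for our groups, because it gives the base space explicitly.

\begin{proposition}\label{prop.factor}
Let $\Gamma$, $H$ and $k$ be as in Theorem \ref{thm.B}. If $H\actson K^H/K$ is isomorphic with the Bernoulli action with base $Y_0$, then $\Gamma\actson K^\Gamma/K$ is isomorphic with the Bernoulli action with base $Y_0\times K^k$.
\end{proposition}
\begin{proof}
Let $\phi:K^H\to Y_0$ be the $K$-invariant map given by the coordinate $e$ of the isomorphism. For $x\in K^\Gamma$, put $y_g=\phi((x_{hg})_{h\in H})$. The variables $y_g$, $g\in\Gamma$, are independent and identically distributed. They determine the restriction of $x$ to each coset $Hg$ up to left translation. Conditionally on $y$, the values of $x$ at a fixed set of coset representatives are independent and Haar distributed.

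Let $j(f_g)\in\{1,2\}$ be a fixed function of $y_g$ that takes both values with positive probability. As in the proof of Lemma \ref{lem.surface}, the kept arcs form a tree on $H\backslash\Gamma$. To each kept arc from $g$ to $g'$, associate $x_g^{-1}x_{g'}\in K$. Condition on $y$ and reveal the tree edge by edge, starting from a root. Each new element is a two-sided translate of a fresh Haar variable or of its inverse. So these elements are independent and Haar distributed, conditionally on $y$. Together with $y$, they determine $x$ up to left translation. The required isomorphism assigns to $g$ the value $y_g$ and the $k$ elements associated with the kept outgoing arcs of $f_g$, ordered by kind.
\end{proof}

By \cite{MRV11}, the action $\F_l\actson K^{\F_l}/K$ is Bernoulli with base $K^l$, and the base gets multiplied by $K$ when we pass from $H$ to $H*\Z$. So for every group $\Gamma$ in Theorem \ref{thm.A}, the action $\Gamma\actson K^\Gamma/K$ is Bernoulli with base $K^{1-\chi(\Gamma)}$. By Theorem \ref{thm.A}, its orbit equivalence class only depends on $\chi(\Gamma)$, and not on $K$.

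\end{document}
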